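\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{question}{Question}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\Afu}{\mathbb A^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
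\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\MTM}{MTM}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reel}{Re}

\begin{document}

\title[Inverse Fourier-Laplace transform]{Inverse Fourier-Laplace transform of an integrable variation of polarized twistor structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an integrable variation of polarized twistor structure on a smooth quasi-projective variety, whose harmonic bundle is irreducible, remains pure and polarized under every rescaling. Nothing is assumed at infinity. If its critical values are algebraic functions, it is therefore the Fourier-Laplace transform of a variation of polarized complex Hodge structure.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth connected quasi-projective complex variety. Let $(E,h,D,\theta)$ be a harmonic bundle on the underlying complex manifold, so that $\nabla^z=D+z^{-1}\theta+z\theta^\dagger$ is flat for every $z\in\CC^*$. An \emph{integrable structure} on it is a pair of endomorphisms $U$ and $Q=Q^\dagger$ of $E$ such that the connection
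\[
\nabla=\nabla^z+\bigl(z\partial_z+z^{-1}U-Q-zU^\dagger\bigr)\frac{dz}{z}
\]
is flat on $X\times\CC^*$. These data form an integrable variation of polarized twistor structure of weight $0$ \cite[Chap.~7]{Sab05}. We call them a \emph{$tt^*$-structure}, after S.~Cecotti and C.~Vafa \cite{CV}. They underlie the pure polarized TERP structures of C.~Hertling \cite{Her} and the polarized variations of noncommutative Hodge structure of \cite{KKP}.

A variation of polarized complex Hodge structure gives an example with $U=0$. The basic examples with $U\neq0$ come from a theorem of C.~Sabbah \cite{Sab08}: the Fourier-Laplace transform, with kernel $e^{-t\tau}$, of such a variation on a Zariski open subset of the $t$-line is a $tt^*$-structure on $\{\tau\neq0\}$. This applies to the Brieskorn lattice of a tame function. The eigenvalues of $U$ are then the \emph{critical values}, and we keep this name for them in general. By the work of T.~Mochizuki \cite{Moc11,Moc15}, the construction admits parameters: one starts on a subvariety of $X\times\Afu$ and restricts the transform to $\tau=1$. We study the converse.

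\begin{question}
Which $tt^*$-structures on $X$ are Fourier-Laplace transforms of variations of Hodge structure?
\end{question}

There is a necessary condition. The fibres of a transform at the various points $\tau\neq0$ are obtained from one another by rescaling $z$, so purity and polarization must survive all rescalings. In the language of \cite{CV}, the solution must be regular along the whole renormalization flow. This fails in general on a point or on a disc (Example~\ref{ex:disc}). Rescalability, studied in \cite{HS07}, is therefore imposed as an additional axiom in irregular Hodge theory \cite{Sab18}. Mochizuki \cite{Moc25} has shown that the integrable twistor $\cD$-modules with real structure which are rescalable along $0$ and $\infty$ are equivalent to exponential Hodge modules.

Two cases were known in which integrability alone is enough to produce Hodge theory. For a \emph{tame} $tt^*$-structure, the harmonic bundle comes from a variation of Hodge structure. This was conjectured in \cite[Conj.~7.2.9]{Sab05} and proved by Hertling and C.~Sevenheck \cite[\S6]{HS10}. For a \emph{rigid} irreducible connection on $\PP^1$, integrability implies rescalability \cite[Th.~0.7]{Sab18}.

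The Main Theorem (\S\ref{subsec:statement}) and Corollary~\ref{cor:main} answer the question in every rank and dimension.
\begin{enumerate}
\item
Every $tt^*$-structure on $X$ has the form $\bigoplus_iT_i\otimes V_i$, where each $V_i$ is constant and the harmonic bundle of each $T_i$ is irreducible.
\item
Each $T_i$ is pure and polarized at all scales. No growth condition at infinity is needed.
\item
If the critical values of $T_i$ are algebraic functions, then $T_i$ is the Fourier-Laplace transform of a variation of polarized complex Hodge structure. In particular it carries an irregular Hodge filtration.
\end{enumerate}
The hypothesis in (3) cannot be dropped, since any holomorphic function is the critical value of a structure of rank one. Under this hypothesis, and up to constant tensor factors, the construction of \cite{Sab08} thus produces all $tt^*$-structures on algebraic varieties.

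The main point is (2), and its proof does not use $\cD$-modules. Near the initial scale, the fibre at $x$ stays pure for $-b_-(x)<\log(\text{scale})<b_+(x)$. We show that the positive functions $b_\pm$ are plurisuperharmonic, so they are constant on $X$. If one of them is finite, the orthonormal frames degenerate at the same scale over all of $X$, and their limit spans a flat subbundle. A theorem of the fixed part (Proposition~\ref{prop:fixed}) then shows that this subbundle splits the original harmonic bundle.

The first step follows Hartogs' classical argument on radii of convergence. It reflects the horizontal pseudoconvexity of period domains \cite{GS}; see \cite{Dan} for the period domain of a harmonic bundle. The model for the second step is the theorem of the fixed part of Hodge theory \cite[\S7]{Sch}. In \S\ref{sec:FL} we deduce (3) from (2). That deduction is a variant of the equivalence in \cite{Moc25}, and relies on Mochizuki's theory and on C.~Simpson's description of variations of Hodge structure as fixed points \cite{Sim}.

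\section{Rescaling a $tt^*$-structure}

\subsection{Harmonic bundles and integrable structures}

A harmonic bundle of rank $n$ on a complex manifold is a $C^\infty$ bundle $E$ with a Hermitian metric $h$ (linear in the first variable), a unitary connection $D=D'+D''$ and an $\End E$-valued $(1,0)$-form $\theta$, such that all the $\nabla^z$ are flat. Morphisms are the $D$-parallel maps commuting with $\theta$ and $\theta^\dagger$. The bundle is \emph{irreducible} if no proper nonzero subbundle is stable under $D$, $\theta$ and $\theta^\dagger$. The orthogonal complement of a stable subbundle is stable, so every harmonic bundle is a direct sum of irreducible ones.

Set $\cA(z)=z^{-1}U-Q-zU^\dagger$. The flatness of $\nabla$ means that
\begin{equation}\label{eq:int}
\nabla^z\cA(z)=-z^{-1}\theta+z\theta^\dagger.
\end{equation}
In particular,
\begin{equation}\label{eq:U}
D''U=0,\qquad[\theta,U]=0,\qquad D'U=[\theta,Q]-\theta.
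\end{equation}

A $tt^*$-structure is called \emph{irreducible} if its harmonic bundle is irreducible. It is called \emph{constant} if it is pulled back from a point. A constant structure is thus a Hermitian vector space with arbitrary endomorphisms $U$ and $Q=Q^\dagger$. Duals, tensor products and exterior powers of $tt^*$-structures are $tt^*$-structures. So is the pull-back by $\iota:z\mapsto-z$, which changes $(\theta,U,Q)$ to $(-\theta,-U,Q)$.

\subsection{Triples and frames}\label{subsec:triples}

A \emph{triple} on a complex manifold $Y$ consists of
\begin{itemize}
\item a holomorphic vector bundle $H$ on $Y\times\CC$,
\item a flat holomorphic connection $\nabla$ over $Y\times\CC^*$ such that $H$ is preserved by $z^2\nabla_{\partial_z}$, and by $z\nabla_\xi$ for all holomorphic vector fields $\xi$ on open subsets of $Y$,
\item a flat nondegenerate sesquilinear pairing $S:H_{y,z}\times H_{y,-z}\to\CC$ ($z\neq0$) with $S(u,v)=\ov{S(v,u)}$.
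\end{itemize}
By radial parallel transport, $S$ also pairs $H_{y,z}$ with $H_{y,z'}$ whenever $z'/z<0$. We write $H_y$ for the restriction of $H$ to $\{y\}\times\CC$.

\begin{definition}
Let $r>0$. An \emph{$r$-frame} at $y$ is a holomorphic frame $e=(e_1,\dots,e_n)$ of $H_y$ near the disc $|z|\leq r$ such that $S(e_i(z),e_j(-z))=\delta_{ij}$ for $|z|=r$.
\end{definition}

For holomorphic sections $u,v$, the function $S(u(z),v(-r^2/\ov z))$ is holomorphic in $z$. Hence an $r$-frame extends to a holomorphic frame on $\CC$, determined by
\begin{equation}\label{eq:reflect}
S\bigl(e_i(z),e_j(-r^2/\ov z)\bigr)=\delta_{ij}\qquad(z\in\CC^*).
\end{equation}

A $tt^*$-structure defines a triple. The bundle $H$ is the pull-back of $E$, with holomorphic structure $D''+z\theta^\dagger+\ov\partial_z$, and $S=h$ on $|z|=1$. The $1$-frames at $y$ are then the orthonormal bases of $E_y$. We use the following standard converse (\cite[Th.~2.19]{Her}, \cite[\S7.2]{Sab05}, \cite[\S2]{Sab08b}).

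\emph{The set of points at which a triple has a $1$-frame is open. On this set, $1$-frames are unique up to unitary matrices, they can locally be chosen to depend smoothly on the point, and they identify the triple with that of a $tt^*$-structure.}

\subsection{Dilatation}\label{subsec:dilat}

Let $T$ be a $tt^*$-structure on a complex manifold $X$, with triple $H$. Put
\[
\Omega=\{(x,s)\in X\times\RR\mid H\text{ has an $e^s$-frame at }x\}\supset X\times\{0\}.
\]
The pull-back of $H$ by $(x,\lambda,z)\mapsto(x,e^\lambda z)$ is a triple on $X\times\CC$. It has a $1$-frame at $(x,\lambda)$ if and only if $(x,\reel\lambda)\in\Omega$. Therefore $\Omega$ is open, and we get a $tt^*$-structure on the tube
\[
\Omega_\CC=\{(x,\lambda)\mid(x,\reel\lambda)\in\Omega\}.
\]
For $(x,s)\in\Omega$ and $|z|=e^s$, let $|\cdot|_{x,s}$ be the norm on $H_{x,z}$ for which $e^s$-frames are orthonormal. These norms form the harmonic metric on $\Omega_\CC$. We also set
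\[
b_\pm(x)=\sup\{b\geq0\mid(x,\pm s)\in\Omega\text{ for all }s\in[0,b]\}\in{}]0,+\infty].
\]
Since $\Omega$ is open, these functions are lower semicontinuous, and $(x,\pm b_\pm(x))\notin\Omega$ when $b_\pm(x)$ is finite.

\begin{definition}
We say that $T$ is \emph{pure at all scales} if $\Omega=X\times\RR$.
\end{definition}

Note that this includes the positivity of the polarization.

\subsection{Statement of the theorem}\label{subsec:statement}

\begin{maintheorem}
Let $X$ be a smooth connected quasi-projective variety and let $T$ be a $tt^*$-structure on the underlying complex manifold.
\begin{enumerate}
\item There is a decomposition $T\simeq\bigoplus_iT_i\otimes V_i$ with $T_i$ irreducible and $V_i$ constant.
\item If $T$ is irreducible, then it is pure at all scales.
\end{enumerate}
\end{maintheorem}

\begin{example}[compare {\cite[Ex.~2.2]{HS10}}]\label{ex:disc}
Let $X$ be the disc $|x|<1$. Take a flat basis $A_1,A_2$ with $S(A_i,A_j)=-\delta_{ij}$, and let $H$ be generated by $z^{-1}A_1+xA_2$ and $zA_2$. For $r|x|<1$, an $r$-frame is given by
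\[
(1-r^2|x|^2)^{-1/2}\bigl(rz^{-1}A_1+rxA_2,\ r\ov xA_1+r^{-1}zA_2\bigr).
\]
It is unbounded as $r|x|\to1$. Hence $b_+(x)=-\log|x|$, the Green function of the disc. The Higgs field is nilpotent and nonzero, so the structure is irreducible. Thus (2) fails on a disc. The fibre at a point $x\neq0$ shows that (2) also fails for constant structures of rank two.
\end{example}

From now on $X$ is smooth, connected and quasi-projective, and $\wt X$ is its universal covering.

\section{A theorem of the fixed part}

\subsection{Two lemmas on plurisubharmonic functions}

\begin{lemma}\label{lem:norm}
Consider a harmonic bundle on a disc with coordinate $y$, and write $\theta=\Theta\,dy$. If $|z|=1$ and $\nabla^zv=0$, then
\[
\partial_y|v|^2=-2h(z^{-1}\Theta v,v),\qquad
\partial_y\partial_{\ov y}|v|^2=2|\Theta v|^2+2|\Theta^\dagger v|^2.
\]
In particular $|v|^2$ is subharmonic.
\end{lemma}

\begin{proof}
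Differentiate $h(v,v)$, using $D_yv=-z^{-1}\Theta v$, $D_{\ov y}v=-z\Theta^\dagger v$ and $D_{\ov y}\Theta=0$.
\end{proof}

The proof of the Main Theorem uses the algebraicity of $X$ only through the next lemma.

\begin{lemma}\label{lem:liouville}
\textup{(1)} A bounded plurisubharmonic function on $X$ is constant.

\textup{(2)} Let $G$ be a real $C^\infty$ function on $\wt X$ such that $dG$ descends to $X$. If $i\partial\ov\partial G\geq\varepsilon\, i\partial G\wedge\ov\partial G$ for some constant $\varepsilon>0$, then $G$ is constant.
\end{lemma}

\begin{proof}
(1) The function extends to a smooth compactification, where the maximum principle applies.

(2) Every tangent vector is tangent to a smooth locally closed curve, so we may assume that $X$ is a compact Riemann surface minus a finite set. Logarithmic cut-offs at the punctures give compactly supported real functions $\chi_j$, equal to $1$ on an exhausting sequence of compact sets, with $\|\partial\chi_j\|_{L^2}\to0$. By Stokes' formula,
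\[
\varepsilon\|\chi_j\partial G\|_{L^2}^2\leq\int\chi_j^2\,i\partial\ov\partial G\leq2\|\partial\chi_j\|_{L^2}\|\chi_j\partial G\|_{L^2}.
\]
Hence $\|\chi_j\partial G\|_{L^2}\to0$, and $dG=0$.
\end{proof}

\subsection{Flat sections which are polynomial in $z$}

A flat section of $\nabla^1$ need not be parallel for $D$: on $X=\CC$, the connection $\nabla^1$ is always trivial. The situation is different for sections which depend polynomially on $z$.

\begin{proposition}\label{prop:fixed}
Let $E$ be any harmonic bundle on $X$. Let $v(z)=\sum_kv_kz^k$ be a Laurent polynomial whose coefficients are $C^\infty$ sections of $E$ over $\wt X$. Assume that $\nabla^zv(z)=0$ for all $z\in\CC^*$, and that $\pi_1(X)$ acts on $v$ through a character $\pi_1(X)\to\CC^*$ independent of $z$. Then
\[
Dv_k=0,\qquad\theta v_k=0,\qquad\theta^\dagger v_k=0\qquad\text{for all }k.
\]
\end{proposition}

\begin{proof}
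We may assume that $v=\sum_{k=0}^mv_kz^k\neq0$ with $m\geq1$ (we allow $v_m=0$). The function $\psi=\sum_k|v_k|^2$ is the mean of $|v(z)|^2$ over $|z|=1$. It is positive, since a nonzero flat section has no zero. Restrict to a holomorphic disc and average the formulas of Lemma~\ref{lem:norm}:
\begin{equation}\label{eq:psi}
\partial_y\psi=-2\sum_{k=0}^{m-1}h(\Theta v_{k+1},v_k),\qquad
\partial_y\partial_{\ov y}\psi=2B,
\end{equation}
where $B=\sum_k\bigl(|\Theta v_k|^2+|\Theta^\dagger v_k|^2\bigr)$.

Put $\varepsilon=1/(4m^2)$ and $\mu_k=\frac12-k\varepsilon$. Then $\mu_k\in[0,1]$ for $-1\leq k\leq m$, and for $0\leq k\leq m$ we have
\[
\mu_k^2+(1-\mu_{k-1})^2=\tfrac12-\varepsilon+\bigl(k^2+(k-1)^2\bigr)\varepsilon^2\leq\tfrac12(1-\varepsilon).
\]
Since $h(\Theta v_{k+1},v_k)=h(v_{k+1},\Theta^\dagger v_k)$, we also have
\[
|h(\Theta v_{k+1},v_k)|\leq\mu_k|\Theta v_{k+1}|\,|v_k|+(1-\mu_k)|\Theta^\dagger v_k|\,|v_{k+1}|.
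\]
Summing over $k$ and applying the Cauchy-Schwarz inequality gives
\[
|\partial_y\psi|^2\leq4B\cdot\tfrac12(1-\varepsilon)\psi=(1-\varepsilon)\,\psi\,\partial_y\partial_{\ov y}\psi.
\]
Thus $G=\log\psi$ satisfies $\partial_y\partial_{\ov y}G\geq\varepsilon|\partial_yG|^2$. Deck transformations change $G$ by constants, so $G$ is constant by Lemma~\ref{lem:liouville}(2). By \eqref{eq:psi}, $\theta v_k=0$ and $\theta^\dagger v_k=0$. The flatness of $v$ then gives $Dv_k=0$.
\end{proof}

\begin{corollary}\label{cor:unique}
Two integrable structures on an irreducible harmonic bundle on $X$ differ by the addition of constant scalars to $U$ and $Q$.
\end{corollary}

\begin{proof}
By \eqref{eq:int}, the difference of the two operators $\cA(z)$ is a flat Laurent polynomial in $\End E$. Its coefficients are therefore endomorphisms of the harmonic bundle.
\end{proof}

For twistor $\cD$-modules this uniqueness is known; see \cite[Rem.~0.6(4)]{Sab18}.

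\section{Proof of the main theorem}

\subsection{Splitting off the constant factors}

Write $E=\bigoplus_iE_i\otimes V_i$, where the $E_i$ are pairwise non-isomorphic irreducible harmonic bundles and the $V_i$ are Hermitian vector spaces. The endomorphism algebra of $E$ is $A=\prod_i\End V_i$.

For $a\in A$, the Laurent polynomial $[\cA(z),a]$ is flat by \eqref{eq:int}. Proposition~\ref{prop:fixed}, applied to $\End E$, shows that $[U,a]$ and $[Q,a]$ belong to $A$. Derivations of $A$ are inner, so there exist $U_0,Q_0\in A$ such that $U-U_0$ and $Q-Q_0$ commute with $A$. As $A$ is stable under adjunction, we may replace $Q_0$ with $\frac12(Q_0+Q_0^\dagger)$.

The pair $(U-U_0,Q-Q_0)$ still satisfies \eqref{eq:int}. Since it commutes with $A$, it comes from integrable structures on the $E_i$. The pair $(U_0,Q_0)$ defines constant structures on the $V_i$. This proves (1).

\subsection{Limits of frames}

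Let $(x_k,s_k)\in\Omega$ converge to $(x,s)\in X\times\RR$, and put $r_k=e^{s_k}$. Fix a holomorphic frame $f$ of $H$ over the product of a ball around $x$ with $\CC$. Choose an $r_k$-frame at $x_k$ and write it as $f\cdot\Phi_k(z)$. Set
\[
c_k=\max_{|z|=r_k}\|\Phi_k(z)\|.
\]
Below, $C$ denotes constants which do not depend on $k$.

\begin{lemma}\label{lem:frames}
We have $c_k\leq C\max_{|z|=r_k}\|\Phi_k(z)^{-1}\|$. On each compact subset of $\CC$, we have $\|\Phi_k^{\pm1}\|\leq Cc_k$. If $(x,s)\notin\Omega$, then $c_k\to\infty$.
\end{lemma}

\begin{proof}
Put $z^*=-r_k^2/\ov z$ and let $\Sigma_k(z)$ be the matrix $\bigl(S(f_i(x_k,z),f_j(x_k,z^*))\bigr)$. The matrices $\Sigma_k^{\pm1}$ are uniformly bounded on compact subsets of $\CC^*$, and \eqref{eq:reflect} reads
\[
{}^t\Phi_k(z)\,\Sigma_k(z)\,\ov{\Phi_k(z^*)}=\mathrm{Id}.
\]
Hence the maxima of $\|\Phi_k\|$ and $\|\Phi_k^{-1}\|$ on $|z|=r_k$ are comparable. The maximum principle bounds both matrices inside the circle, and the same identity then bounds them outside.

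If a subsequence of $c_k$ is bounded, Montel's theorem gives a subsequence along which $\Phi_k$ and $\Phi_k^{-1}$ converge. The limit defines an $e^s$-frame at $x$.
\end{proof}

\subsection{The interval of purity does not depend on the point}

\begin{proposition}\label{prop:b}
For every $N>0$, the functions $\min(b_\pm,N)$ are plurisuperharmonic. Consequently $b_+$ and $b_-$ are constant on $X$.
\end{proposition}

\begin{proof}
We treat $b_+$; for $b_-$, change the sign of $\lambda$. Let $\varphi$ be a holomorphic map from a neighbourhood of the closed unit disc $\ov\Delta$ to a ball in $X$. Let $g$ be a polynomial such that
\[
0<\reel g<b_+\circ\varphi\quad\text{on }\partial\Delta.
\]
Then $\reel g>0$ on $\ov\Delta$. We claim that $\reel g<b_+\circ\varphi$ on $\ov\Delta$.

For $\nu\in[0,1]$, consider the holomorphic disc $\varphi_\nu(y)=(\varphi(y),\nu g(y))$ in $X\times\CC$. The boundaries of all these discs lie in a compact subset of $\Omega_\CC$. Let $I$ be the set of $\nu$ such that $\varphi_\nu(\ov\Delta)\subset\Omega_\CC$. It is open and contains $0$.

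To see that $I$ is closed, choose a flat frame of $H$ over the product of the ball with the universal covering of $\CC^*$, and let $v$ be one of its vectors. For $\nu\in I$ and $\alpha\in[0,2\pi]$, consider the function
\[
y\longmapsto\bigl|v\bigl(\varphi(y),e^{\nu g(y)+i\alpha}\bigr)\bigr|^2_{\varphi(y),\,\nu\reel g(y)}.
\]
It is subharmonic, by Lemma~\ref{lem:norm} applied at $z=e^{i\alpha}$ to the pull-back by $\varphi_\nu$ of the harmonic bundle on $\Omega_\CC$. Its boundary values are bounded independently of $\nu$ and $\alpha$, so the function itself is too.

On the compact set of parameters $(y,\nu,\alpha)$, the flat frame and the holomorphic frame $f$ differ by bounded matrices. Hence the vectors of $f$ have uniformly bounded harmonic norms. This says that the matrices $\Phi^{-1}$ of Lemma~\ref{lem:frames} are uniformly bounded on their circles. By that lemma, $I$ is closed. So $I=[0,1]$, and the claim follows.

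On $\partial\Delta$, the function $b_+\circ\varphi$ is positive and lower semicontinuous. Its mean is therefore the supremum of the means $\reel g(0)$ of the functions $\reel g$ as above. By the claim, this mean is at most $b_+(\varphi(0))$. This proves the first assertion, and Lemma~\ref{lem:liouville}(1) gives the second.
\end{proof}

\subsection{Moving a flat section to the initial scale}

Let $F$ be a $tt^*$-structure on $X$, with triple $K$. The pairing defines a flat antilinear isomorphism
\[
\kappa:K_{x,z}\longrightarrow K^\vee_{x,-z},\qquad\kappa(u)=S(\,\cdot\,,u).
\]
Call a holomorphic section $v$ of $K$ over $\wt X\times\CC^*$ \emph{moderate} if it is flat along $\wt X$ and $z^Nv$ extends holomorphically to $\wt X\times\CC$ for some $N$. Fix $x_o\in\wt X$.

\begin{proposition}\label{prop:move}
Let $v$ and $v'$ be moderate sections of $K$ and $K^\vee$. Assume that $\pi_1(X)$ acts on $v$ through a character independent of $z$. Assume also that, for some $R>0$, the vectors $\kappa v(x_o,z)$ and $v'(x_o,-z)$ span the same line whenever $|z|=R$. Then the section of $F$ obtained by transporting $v(\cdot,R)$ radially to $z=1$ is killed by $\theta$ and $\theta^\dagger$.
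\end{proposition}

\begin{proof}
Let $M$ be the smallest local subsystem of $\ker\nabla$ on $\wt X\times\CC^*$ such that $v$ is a section of $\cO\otimes M$. Define $M'$ from $v'$ in the same way. The sections $\nabla_{\partial_z}^jv$ ($j\geq0$) are moderate. By Taylor's formula in a flat frame, they span every fibre of $\cO\otimes M$. In particular $\pi_1(X)$ acts on $M$ through the given character. By analytic continuation, $M$ is also the smallest local subsystem containing the vectors $v(x_o,z)$ for $|z|=R$, and similarly for $M'$. Hence $\kappa M=M'$.

We now use the identification of $K$ with the pull-back of $F$. By \eqref{eq:reflect}, the pairing between $K_{x,z}$ and $K_{x,-1/\ov z}$ is $h$. Define sections $u_j$ of $K$ by
\[
h\bigl(\,\cdot\,,u_j(x,z)\bigr)=(\nabla_{\partial_z}^jv')(x,-1/\ov z).
\]
They are holomorphic in $z$ and flat along $\wt X$. Since $\kappa M=M'$, they span $\cO\otimes M$. Each of them has a pole at $z=\infty$ whose order is bounded independently of $x$.

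Thus the restriction of $\cO\otimes M$ to $\{x_o\}\times\CC^*$ is spanned by meromorphic sections near $0$ and near $\infty$. It extends to a subbundle of $F_{x_o}\otimes\cO_{\PP^1}$, which is algebraic. So every vector of $M_{x_o,1}$ is the value at $1$ of a polynomial section $u(z)$ of this subbundle.

Extend $u$ by parallel transport along $\wt X$. Near $z=0$ and at $x_o$, it is a finite linear combination of the $\nabla_{\partial_z}^jv$, with coefficients meromorphic in $z$. By flatness, the same formula holds on all of $\wt X$. Near $z=\infty$ we argue in the same way with the $u_j$. Therefore $u(x,z)$ is a Laurent polynomial in $z$ of bounded degree. By Proposition~\ref{prop:fixed}, it is killed by $\theta$ and $\theta^\dagger$.

This shows that all sections of $M$ over $\wt X\times\{1\}$ are killed by $\theta$ and $\theta^\dagger$. The transport of $v(\cdot,R)$ is one of them.
\end{proof}

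\subsection{Degeneration at a finite scale}

We now prove (2). Assume that one of the constants $b_\pm$ is finite, and put $R=e^{\pm b_\pm}$. We shall show that $E$ is reducible. By Proposition~\ref{prop:b}, there is a sequence $r_k\to R$ such that $H$ has $r_k$-frames at \emph{every} point of $X$, whereas it has no $R$-frame.

\subsubsection*{A bound for the Higgs fields}
The $r_k$-frames define a harmonic bundle $(E_k,h_k,D_k,\theta_k)$ on $X$. In these frames, the connection $\nabla$ along $X$ is
\begin{equation}\label{eq:nablak}
D_k+(r_k/z)\,\theta_k+(z/r_k)\,\theta_k^\dagger.
\end{equation}
Looking at $z=0$, we see that the eigenvalues of $\theta_k$ are those of $\theta/r_k$.

We use Simpson's estimate (\cite[Lemma~2.7]{Sim}; for the local form, \cite[Prop.~2.1]{Moc16}). It says that, for a harmonic bundle on a disc, $|\theta|_h$ is bounded on any smaller disc in terms of the two radii, the rank and a bound for the eigenvalues of $\theta$. Applied to coordinate discs, it shows that $|\theta_k|_{h_k}$ is bounded on compact subsets of $X$, uniformly in $k$.

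\subsubsection*{The limit subbundle}
Choose $r_k$-frames $e^{(k)}$ at the image of $x_o$ in $X$, which we also denote by $x_o$. By Lemma~\ref{lem:frames}, $c_k\to\infty$. After passing to a subsequence, $e^{(k)}/c_k$ converges on compact subsets of $\CC$ to a nonzero $n$-tuple $e^{(\infty)}$ of holomorphic sections of $H_{x_o}$. On $|z|=R$ we have
\[
S\bigl(e^{(\infty)}_i(z),e^{(\infty)}_j(-z)\bigr)=\lim_k\delta_{ij}/c_k^2=0.
\]
Let $W$ be the subbundle of $H_{x_o}$ generically spanned by $e^{(\infty)}$. Since $S$ is nondegenerate, its rank $p$ satisfies $0<p<n$.

For a smooth path $\gamma$ from $x_o$ to $x$, let $P_\gamma(z):H_{x_o,z}\to H_{x,z}$ be the parallel transport ($z\neq0$).

\begin{lemma}\label{lem:W}
The bundle $P_\gamma W$ extends across $z=0$ as a subbundle of $H_x$. If $\gamma$ is a loop, then $P_\gamma W=W$.
\end{lemma}

\begin{proof}
Transporting $e^{(k)}$ along $\gamma$ with $D_k$ gives an $r_k$-frame $e^{(k)}_\gamma$ at $x$. Write
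\[
e^{(k)}_\gamma=\bigl(P_\gamma e^{(k)}\bigr)\cdot G_k(z).
\]
By \eqref{eq:nablak}, the bound on $\theta_k$ and Gronwall's inequality, the holomorphic matrices $G_k^{\pm1}$ are uniformly bounded on compact subsets of $\CC^*$. Along a subsequence, $G_k$ converges to an invertible matrix $G$. Then $e^{(k)}_\gamma/c_k$ converges to $(P_\gamma e^{(\infty)})\cdot G$ on $\CC^*$. By the maximum principle it converges on $\CC$. So $P_\gamma W$ is generically spanned by sections which are holomorphic at $0$. This proves the first assertion.

If $\gamma$ is a loop, $e^{(k)}_\gamma$ differs from $e^{(k)}$ by a constant unitary matrix. The limit then generically spans $W$ as well.
\end{proof}

\subsubsection*{Construction of moderate sections}
Choose a nowhere vanishing holomorphic section of $\bigwedge^pW$ on $\CC$. Extend it by parallel transport along $\wt X$ to a holomorphic section $w$ of $\bigwedge^pH$ over $\wt X\times\CC^*$. By Lemma~\ref{lem:W}, a loop $\gamma$ multiplies $w$ by an eigenvalue of $\bigwedge^pP_\gamma(z)$. This eigenvalue does not depend on $z$, because $\nabla$ is flat on $X\times\CC^*$.

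Fix $x\in\wt X$, reached from $x_o$ along a path $\gamma$. By Lemma~\ref{lem:W}, near $z=0$ we can write $w(x,z)=\phi(z)w_x(z)$. Here $w_x$ is holomorphic and nonzero at $0$, and $\phi$ is holomorphic without zeros on a punctured disc. Since $z\nabla_\xi$ preserves $H$, we have $\|P_\gamma(z)^{\pm1}\|\leq e^{C/|z|}$ near $0$, so $\log|\phi(z)|=O(1/|z|)$. It follows that $\phi(z)$ is the product of $z^de^{c/z}$ with a holomorphic unit, for some $d\in\ZZ$ and $c\in\CC$. The exponential factor cancels in $\phi(z)\phi(-z)$, which is thus meromorphic at $0$.

We therefore put
\[
K=\textstyle\bigwedge^pH\otimes\iota^*\bigwedge^pH,\qquad v(x,z)=w(x,z)\otimes w(x,-z).
\]
Then $K$ is the triple of the $tt^*$-structure $F=\bigwedge^pT\otimes\iota^*\bigwedge^pT$, and $v(x,\cdot)$ is meromorphic at $0$ for each $x$. For each $N$, the points $x$ where its pole has order at most $N$ form a closed analytic subset of $\wt X$. These subsets cover $\wt X$, so one of them equals $\wt X$ by Baire's theorem. Thus $v$ is moderate.

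The frames dual to the $e^{(k)}$ are $r_k$-frames of $H^\vee$. On $|z|=r_k$, their value at $-z$ is $\kappa e^{(k)}(z)$. By Lemma~\ref{lem:frames}, they converge along a subsequence after division by the same numbers $c_k$. The limit generically spans a subbundle $W'$ of $H^\vee_{x_o}$ such that $W'_{-z}=\kappa W_z$ for $|z|=R$. The construction above, applied to $T^\vee$ and $W'$, gives a moderate section $v'$ of $K^\vee$. The pair $v,v'$ satisfies the hypotheses of Proposition~\ref{prop:move}.

\subsubsection*{End of the proof}
Let $w_1$ and $w_2$ be the radial transports of $w(\cdot,R)$ to $z=1$ and of $w(\cdot,-R)$ to $z=-1$. They are nowhere vanishing sections of $\bigwedge^pE$ over $\wt X$. Moreover, $w_1$ spans the determinant of a $\nabla^1$-flat subbundle $W_1\subset E$ of rank $p$, defined on $X$.

The Higgs field of $F$ is $\theta\otimes1-1\otimes\theta$. So Proposition~\ref{prop:move} gives
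\[
\theta w_1\otimes w_2=w_1\otimes\theta w_2,\qquad
\theta^\dagger w_1\otimes w_2=w_1\otimes\theta^\dagger w_2.
\]
Hence $\theta$ and $\theta^\dagger$, acting as derivations, preserve the line $\bigwedge^pW_1$. They therefore preserve $W_1$, and so does $D=\nabla^1-\theta-\theta^\dagger$. As $0<p<n$, the harmonic bundle $E$ is reducible. This completes the proof of the Main Theorem.\qed

\section{Application to the Fourier-Laplace transform}\label{sec:FL}

\subsection{The results we use on twistor $\cD$-modules}\label{subsec:facts}

For a smooth quasi-projective variety $Y$, let $\MTM(Y)$ be the abelian category of algebraic mixed twistor $\cD$-modules \cite[Chap.~14]{Moc15}. It has a faithful exact functor $\Xi$ to holonomic $\cD_Y$-modules. Pure objects are considered up to the standard twists which shift the weight.

\begin{enumerate}
\item[(A)]
The simple objects of $\MTM(Y)$ are the minimal extensions $\IC(F)$ of irreducible wild harmonic bundles $F$ on smooth connected locally closed subvarieties. The bundle $F$ is determined by $\IC(F)$ on a dense open subset. If the eigenvalues of its Higgs field have zero residues, then $\Xi\IC(F)$ is simple. Two such objects with zero residues and isomorphic $\cD$-modules are isomorphic \cite[Th.~1.4.4 and Chap.~19]{Moc11}.

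\item[(B)]
A harmonic bundle whose Higgs eigenvalues are differentials of algebraic functions is wild, with zero residues \cite[Chaps.~7 and~15]{Moc11}.

\item[(C)]
Pull-back, twist by $e^{\pm t\tau/z}$ and direct image define functors
\[
\FT_-:\MTM(X\times\Afu_t)\to\MTM(X\times\Afu_\tau),\quad
\FT_+:\MTM(X\times\Afu_\tau)\to\MTM(X\times\Afu_t).
\]
They lift the partial Fourier-Laplace transformations of $\cD$-modules, which are mutually inverse equivalences \cite[Chaps.~11 and~14]{Moc15}.

\item[(D)]
If $\VV$ is a variation of polarized complex Hodge structure, then $\IC(\VV)$ comes from a complex Hodge module and is integrable \cite[\S13.5]{Moc15}, \cite[Chap.~1]{Sab18}. The object $\FT_-\IC(\VV)$ is then integrable, and homogeneous for the action $(\tau,z)\mapsto(\rho\tau,\rho z)$ of $\CC^*$ \cite[\S1.5]{Moc25}. Homogeneous means that this action lifts to the object, with generator $\nabla_{\tau\partial_\tau+z\partial_z}$. Where it is smooth, an integrable pure object is a $tt^*$-structure.
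\end{enumerate}

For $|\rho|=1$, the substitution $z\mapsto\rho z$ commutes with $z\mapsto-1/\ov z$. It therefore acts on all these constructions by transport of structure, and it replaces a Higgs field $\theta$ with $\rho^{-1}\theta$.

\begin{definition}
Let $\VV$ be a variation of polarized complex Hodge structure on a smooth locally closed subvariety of $X\times\Afu_t$. A $tt^*$-structure $T$ on $X$ is the \emph{Fourier-Laplace transform} of $\VV$ if $\FT_-\IC(\VV)$ is smooth over $X\times\CC^*$ and its restriction to $\tau=1$ is isomorphic to $T$.
\end{definition}

When $X$ is a point, this is the construction of \cite{Sab08}.

\subsection{Inversion}

\begin{lemma}\label{lem:du}
On a dense open subset, every eigenvalue of the Higgs field of a $tt^*$-structure is $-du$ for some critical value $u$.
\end{lemma}

\begin{proof}
On a dense open subset, the commuting holomorphic operators $\theta$ and $U$ locally decompose $E$ into joint generalized eigenbundles. Let $\pi$ be the projector onto one of them. The form $D'\pi$ is off-diagonal for $\pi$, and $\pi$ commutes with $U$ and $\theta$. So \eqref{eq:U} gives
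\[
d\tr(\pi U)=\tr(\pi D'U)=-\tr(\pi\theta).\qedhere
\]
\end{proof}

The next statement is the form of Mochizuki's equivalence \cite[\S1.5]{Moc25} that we need. We give a proof because our hypothesis says nothing about extensions to the boundary.

\begin{theorem}\label{th:inversion}
Let $T$ be a $tt^*$-structure on $X$ which is pure at all scales and whose critical values are algebraic functions. Then $T$ is a direct sum of Fourier-Laplace transforms of irreducible variations of polarized complex Hodge structure.
\end{theorem}

\begin{proof}
By hypothesis, the pull-back of $H$ by $(x,\tau,z)\mapsto(x,z/\tau)$ is the triple of a $tt^*$-structure $\wh T$ on $X\times\CC^*$. It is homogeneous. Its harmonic bundle $\wh E$ has Higgs field $\tau\theta-U\,d\tau$. By Lemma~\ref{lem:du} and its proof, the eigenvalues of this field are the $-d(\tau u)$. By (B), $\wh E$ is wild with zero residues.

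We may assume that $\wh E$ is irreducible. Indeed, the circle $|\rho|=1$ acts continuously by $*$-automorphisms on the endomorphism algebra of $\wh E$, which is a product of matrix algebras. This action is generated by the commutator with a skew-Hermitian element. Unless the algebra is $\CC$, it therefore fixes a nontrivial orthogonal projector. Such a projector is $\nabla$-flat. It splits $T$ into two structures satisfying the hypotheses, and we conclude by induction on the rank.

Put $\cN=\FT_+\IC(\wh E)$. By (A) and (C), $\Xi\cN$ is simple. So $\cN$ is simple, and $\cN=\IC(F)$ for some irreducible harmonic bundle $F$, whose Higgs field we call $\eta$.

For $|\rho|=1$, both $\IC(\wh E)$ and the kernel $e^{t\tau/z}$ are invariant under $(\tau,z)\mapsto(\rho\tau,\rho z)$. Hence $\cN$ is invariant under $z\mapsto\rho z$. Choose $\rho$ of infinite order. On a dense Zariski open subset, we get an isomorphism of harmonic bundles $(F,\eta)\simeq(F,\rho\eta)$, which is unitary after multiplication by a scalar.

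We now argue as in \cite[Lemma~4.1]{Sim}. The eigenbundles of this isomorphism are orthogonal and parallel for the unitary connection, and $\eta$ multiplies the eigenvalue by a fixed factor $\rho^{\pm1}$. By irreducibility they form a single string $F=\bigoplus_pF^p$, with $\eta(F^p)\subset\Omega^1\otimes F^{p-1}$. Thus $F$ underlies a variation of polarized complex Hodge structure $\VV$.

The $\cD$-module of $\FT_-\IC(\VV)$ is $\Xi\IC(\wh E)$, so this object is simple. By (D) it is generically a $tt^*$-structure, and its residues vanish by Lemma~\ref{lem:du}. By (A), it is isomorphic to $\IC(\wh E)$. In particular it is smooth over $X\times\CC^*$, with harmonic bundle $\wh E$.

We now have two homogeneous integrable structures on $\wh E$. By Corollary~\ref{cor:unique}, applied on $X\times\CC^*$, their operators $\nabla_{\tau\partial_\tau+z\partial_z}$ differ by a scalar $cz^{-1}-q-\ov cz$, with $c\in\CC$ and $q\in\RR$. Neither operator has a pole at $z=0$, so $c=0$. Both generate actions of $\CC^*$, so $q\in\ZZ$. Shifting the indices $p$ of $\VV$ by an integer, we arrange that $q=0$. It remains to restrict to $\tau=1$.
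\end{proof}

\begin{corollary}\label{cor:main}
Let $T$ be an irreducible $tt^*$-structure on a smooth connected quasi-projective variety $X$.
\begin{enumerate}
\item
If the critical values of $T$ are algebraic functions, then $T$ is the Fourier-Laplace transform of an irreducible variation of polarized complex Hodge structure. The flat bundle $(E,\nabla^1)$ then carries an irregular Hodge filtration.
\item
With no hypothesis on the critical values, each fibre $T_x$ is a direct sum of Fourier-Laplace transforms of variations of polarized complex Hodge structure on subvarieties of $\Afu$. In particular the connection on $H_x$ is of exponential type at $z=0$: formally and without ramification, it is a direct sum of regular connections twisted by factors $e^{-u/z}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the Main Theorem, $T$ is pure at all scales.

For (1), apply Theorem~\ref{th:inversion}; the sum has one term because $T$ is irreducible. The rescaled family $\wh T$ extends across $\tau=0$ as the integrable twistor $\cD$-module $\FT_-\IC(\VV)$. So $T$ is rescalable in the sense of \cite[\S1.4]{Moc25}, where the irregular Hodge filtration of such an object is constructed.

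For (2), apply Theorem~\ref{th:inversion} to $T_x$, the base being a point. The $\cD$-module of a Hodge module has regular singularities, and the Laplace transform of a regular holonomic module on the line is of exponential type at infinity \cite{Mal}.
\end{proof}

\end{document}
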